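\documentclass[11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\QE}{\mathsf{Q}_{\mathsf E}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\QC}{\mathsf{QC}}
\newcommand{\FC}{\mathsf{FC}}
\newcommand{\cert}{\mathsf{cert}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}

\title{An optimal separation between zero-error and\\ bounded-error quantum query complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For total Boolean functions, zero-error quantum query complexity ($\Q_0$) is at most quartic in bounded-error quantum query complexity ($\Q$). The largest known gap has been the quadratic one given by $\mathsf{OR}$.

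We show that the quartic bound has the optimal exponent: for every $\eta>0$ there are total functions with $\Q_0\ge \Q^{4-\eta}$. The same functions satisfy $\Q_0\ge\R^{2-\eta}$, where $\R$ is bounded-error randomized query complexity, and this exponent is optimal too. The lower bound runs the algorithm on a sum-of-squares pseudo-distribution over probabilistically checkable proofs of a false statement.

We also show that exact quantum certification complexity is $O(\QC\cdot\deg)=O(\Q^3)$ for every total function. Hence neither polynomial degree nor certification complexity could have given the quartic separation.
\end{abstract}

\tableofcontents

\section{Introduction}

A zero-error algorithm may give up, but any answer it gives is correct. Classically, the price of this guarantee is understood. The algorithm can answer only when the bits it has read form a certificate. For total functions $\R_0=O(\R^2\log\R)$ \cite{KT16}, and this is nearly tight \cite{ABB17}.

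A quantum algorithm can exclude a wrong answer by interference, without ever holding a certificate, and the corresponding question has been open since the first papers on the model \cite{BBC01,BCWZ99}. The upper bound on $\Q_0$ has gone from $O(\Q^6)$ \cite{BBC01} to $\widetilde O(\Q^5)$ \cite{BK19} to $O(\Q^4)$ \cite{ABK21}. To our knowledge, the best separation is still the quadratic one, $\Q_0(\mathsf{OR}_n)=n$ against $\Q(\mathsf{OR}_n)=\Theta(\sqrt n)$.

The obstacle is a shortage of techniques. The usual lower bounds on $\Q_0$ either apply to $\Q$ as well or are at most the polynomial degree, which is $O(\Q^2)$ \cite{ABK21}. Kayal, Laplante, Larroque, Pr\=usis and Vihrovs \cite{KLL26} recently proposed another lower bound, the cost $\Q_0^\cert$ of certifying a known input with zero error. We settle the exponent relating $\Q_0$ to $\Q$, and show that it is beyond the reach of certification.

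\subsection{Zero error as an identity}

The probability $q(x)$ that a $T$-query algorithm answers $0$ is a polynomial of degree at most $2T$. If $I$ is the indicator of a $1$-certificate, then zero error implies the identity $qI=0$. A low-degree identity is respected by every linear functional on low-degree polynomials. This includes \emph{pseudo-expectations}, which are nonnegative on squares but need not come from any distribution on inputs. Bounded-error correctness is only an inequality, and a pseudo-expectation may violate it.

We therefore look for a function that is easy on actual inputs and hard on pseudo-inputs. The difficulty is that the promise to answer with probability $1/2$ is also an inequality. A zero-error algorithm may give up on any pseudo-input that it can recognize. Our pseudo-inputs must contain a $1$-certificate and still imitate actual $0$-inputs.

\subsection{Our contributions}

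\subsubsection{A quartic separation}

\begin{theorem}[zero error versus bounded error]\label{thm:main}
For every $\eta>0$ there is a sequence of total Boolean functions $F$ with $\Q(F)\to\infty$ such that
\[
\Q_0(F)\ge \Q(F)^{4-\eta}\qquad\text{and}\qquad \Q_0(F)\ge\R(F)^{2-\eta}.
\]
\end{theorem}

Both exponents are optimal, by $\Q_0=O(\Q^4)$ and $\Q_0=O(\R_0)=O(\R^2\log\R)$. The lower bound holds for every algorithm that never answers $0$ on a $1$-input and answers $0$ with probability at least $1/2$ on each $0$-input. In particular it holds for exact algorithms.

\subsubsection{Certification is at most cubic}

\begin{theorem}[upper bound on exact quantum certification]\label{thm:cert}
For every total Boolean function $f$,
\[
\Q_0^\cert(f)\le\QE^\cert(f)=O\bigl(\QC(f)\deg(f)\bigr)=O\bigl(\Q(f)^3\bigr).
\]
\end{theorem}

In contrast, classical certificate complexity can be nearly quartic in $\Q$ \cite{AIK26,BK26}.

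\subsection{Key ideas of the construction}

In this overview we ignore factors $m^{O(\eps)}$. We start from a narrow DNF $g$ on $m$ bits whose approximate degree is nearly $m$. An input to $F$ has three parts: a string that hides an address, an array with one cell for each address, and a string $w$ of length $m^2$. The string $w$ is an alleged probabilistically checkable proof (PCP) that a secret-shared string $t$ satisfies $g(t)=0$.

The function is $1$ if some cell is valid. A valid cell proves that it sits at the hidden address. It also lists about $m$ shares showing that $g(t)=1$, and the PCP verifier, run with coins fixed for that address, must confirm them.

For an actual $w$, many of these confirmations are errors of the verifier. A string of length $m^2$ can arrange only about $m^2$ errors in total, and a valid cell uses $m$ of them. A bounded-error algorithm recognizes errors by rerunning the verifier with its own coins, and follows them to the valid cell in $\sqrt m$ quantum queries.

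A pseudo-expectation, however, can supply a proof of the false statement that passes every test and looks like an honest proof up to degree $m^2$. There are then no errors to follow, and finding the cell takes $m^2$ queries.

\subsection{Related work}

Nearly quartic separations from $\Q$ are known for deterministic query complexity \cite{ABB17} and certificate complexity \cite{AIK26,BK26}, and one was recently reported for $\R$ \cite{Ope26}. None of these measures is a lower bound on $\Q_0$. Sums of squares were related to quantum queries in \cite{KLW15}, for computation in expectation.

The array of cells is the cheat sheet of Aaronson, Ben-David and Kothari \cite{ABK16}, and our address blocks adapt their separation of $\Q$ from certificate complexity. The elimination by random pivots is in the style of \cite{SYZ04}. The function $g$ is built from Sherstov's DNFs \cite{She22}.

Our PCP uses standard algebraic components \cite{BFLS91,RS96,BS08} and Shamir's secret sharing \cite{Sha79,BGW88}. Its hiding property rests on a polynomial construction of Aaronson and Wigderson \cite{AW09}, which also appears in work on zero-knowledge PCPs \cite{GOS24}. Park and Fan \cite{PF26} recently obtained zero-knowledge PCPs of quasilinear length. We need a property that zero knowledge does not provide by itself, namely a positive pseudo-expectation over proofs of a false statement, so we give a direct construction. The positivity argument is that of Grigoriev \cite{Gri01} and Schoenebeck \cite{Sch08}.

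Theorem~\ref{thm:cert} corrects an approximate computation exactly. The closest use of this strategy is for composed functions, in \cite{CKM26} and in the work of Pednekar and Podder that it extends.

\section{Preliminaries}

\subsection{Query and certification measures}

The measures $\Q$ and $\R$ allow error $1/3$, and $\QE$ allows none. For $\Q_0$, the algorithm never errs but may answer $\bot$ with probability at most $1/2$.

\begin{definition}[certification complexity \cite{KLL26}]
For an input $z$, the partial function $f_z^\cert$ is $1$ at $z$ and $0$ at every $x$ with $f(x)\ne f(z)$. For a measure $\mathsf M$, let $\mathsf M^\cert(f)=\max_z\mathsf M(f_z^\cert)$.
\end{definition}

A fractional certificate at $z$ consists of weights $v_i\ge0$ with $\sum_{i:x_i\ne z_i}v_i\ge1$ whenever $f(x)\neq f(z)$. The least total weight, maximized over $z$, is $\FC(f)$. Quantum certificate complexity satisfies $\QC=\Q^\cert=\Theta(\sqrt{\FC})$ \cite{Aar08,Tal13}.

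\subsection{Pseudo-expectations}

Let $\F$ be the field of prime order $p$, and let $\omega=e^{2\pi i/p}$. A function on $\F^M$ has \emph{degree at most $d$} if it is a sum of functions of at most $d$ coordinates each. Equivalently, it is a linear combination of characters $\omega^{\langle\xi,w\rangle}$ with $\xi$ of Hamming weight at most $d$.

\begin{definition}[pseudo-expectation]
A pseudo-expectation of degree $d$ is a linear functional $\pE$ on complex functions of degree at most $d$, such that $\pE[1]=1$ and $\pE[|q|^2]\ge0$ whenever $q$ has degree at most $d/2$.
\end{definition}

The Cauchy--Schwarz inequality holds for functions of degree at most $d/2$. A nonnegative function of at most $d/2$ coordinates is a square, so its pseudo-expectation is nonnegative.

\subsection{Known tools}

\begin{fact}[low-degree testing and correction \cite{RS96}]\label{fact:ld}
Let $1\le d\le p/10$. There are nonadaptive procedures that make $O(d^3\log(1/\delta))$ queries to a table $\F^c\to\F$ and behave as follows. The \emph{tester} always accepts a polynomial of total degree at most $d$, and rejects with probability at least $1-\delta$ if the table has relative distance more than $(d+2)^{-2}$ from all of them. If the table is within that distance of such a polynomial $P$, the \emph{corrector} returns $P(x)$ at any given $x$ with probability at least $1-\delta$, and always if the table equals $P$.
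\end{fact}

\begin{fact}[quantum connectivity \cite{BR12,JK17}]\label{fact:st}
Fix a graph with a source and a sink, and let a query reveal whether an edge is present. Suppose that either the present edges carry a unit source--sink flow $\theta$ of energy $\sum_e\theta_e^2\le R$, or some source--sink cut has at most $K$ edges, all absent. The two cases can be distinguished with $O(1+\sqrt{RK})$ quantum queries.
\end{fact}

\begin{fact}\label{fact:cube}
After $K$ edges are deleted from a Boolean hypercube, at most $2K$ vertices lie outside a largest component.
\end{fact}

Indeed, every other component has at most half of the vertices, so it has at least as many boundary edges as vertices. We also use that an $\F$-valued function on the vertices of a connected graph is the net outflow of an $\F$-valued flow if and only if its values sum to zero.

\subsection{A hard DNF with a small circuit}

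Throughout Sections~\ref{sec:pcp} and~\ref{sec:sep}, $\eps>0$ is a sufficiently small constant and $m$ is large in terms of $\eps$. We write $A\lesssim B$ if $A\le m^{C\eps}B$ for an absolute constant $C$. In particular, $A\lesssim1$ implies $A\le m^{1/10}$ wherever we use it.

For a gate $v$ of a circuit, let $n_v$ be the number of inputs with a path to $v$. Inputs count as gates, with $n_v=1$.

\begin{lemma}\label{lem:g}
For infinitely many $m$ there are a function $g:\zo^m\to\zo$ and distributions $\nu_0,\nu_1$ on $\zo^m$ such that:
\begin{enumerate}[label=(\roman*)]
\item $g$ has a DNF of width $\mathrm{polylog}(m)$;
\item $g$ has a circuit of binary NAND gates with $\sum_v n_v\le m^{1+\eps}$;
\item $\nu_0$ and $\nu_1$ have the same marginal on every set of at most $m^{1-\eps}$ coordinates;
\item $\Pr_{t\sim\nu_b}[g(t)\ne b]\le m^{-2}$ for $b\in\zo$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:g}. A \emph{term} always means a term of this DNF, viewed as a partial assignment $\tau$. By (iii) and (iv), the output gate has $n_{\rm out}>m^{1-\eps}$.

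\section{Proofs and pseudo-proofs}\label{sec:pcp}

\subsection{Secret sharing and the main proposition}

Let $h$ be the power of two in $[m^\eps,2m^\eps)$. The prime $p$ is fixed in Section~\ref{sec:encoding}, and satisfies $2h<p\lesssim1$.

\begin{definition}[sharing]
The depth-$0$ sharing of $a\in\F$ is $a$ itself. A depth-$(j+1)$ sharing of $a$ consists of depth-$j$ sharings of $q(1),\dots,q(2h)$, for some polynomial $q$ of degree less than $h$ with $q(0)=a$. In a \emph{random} sharing, every such polynomial is chosen uniformly, with fresh randomness.
\end{definition}

A depth-$j$ sharing is thus a vector of \emph{shares} $\sigma_\pi$, for $\pi\in[2h]^j$. Let $\lambda_1,\dots,\lambda_{2h}$ be the interpolation coefficients with $q(0)=\sum_i\lambda_iq(i)$ whenever $\deg q<2h$. They are all nonzero. Put $\lambda_\pi=\lambda_{\pi_1}\cdots\lambda_{\pi_j}$.

\begin{lemma}\label{lem:share}
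Depth-$j$ sharings have the following properties.
\begin{enumerate}[label=(\roman*)]
\item In a random sharing of $a$, any set of fewer than $h^j$ shares has a distribution independent of $a$.
\item Sharings of different values differ in at least $h^j$ shares.
\item If $\sigma,\sigma'$ share $a,a'$, then $\sum_\pi\lambda_\pi\sigma_\pi=a$ and $\sum_\pi\lambda_\pi\sigma_\pi\sigma'_\pi=aa'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Use induction on $j$. For (i), at most $h-1$ of the $2h$ parts contain $h^{j-1}$ or more of the chosen shares, and any $h-1$ of the values $q(i)$ are uniform. For (ii), distinct polynomials of degree less than $h$ differ at more than $h$ of the $2h$ points. For (iii), a product of two such polynomials has degree less than $2h$.
\end{proof}

Let $j_0$ be least with $h^{j_0}\ge m$. It is bounded in terms of $\eps$, so $(2h)^{j_0}\lesssim m$. An \emph{encoding} of $t\in\zo^m$ is a tuple $\sigma=(\sigma^1,\dots,\sigma^m)$ in which $\sigma^i$ is a depth-$j_0$ sharing of $t_i$. A \emph{claim} is a triple $\alpha=(i,\pi,\gamma)\in[m]\times[2h]^{j_0}\times\F$. It is \emph{true of} $\sigma$ if $\sigma^i_\pi=\gamma$. There are $\lesssim m^2$ claims.

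\begin{proposition}[pseudo-proofs]\label{prop:pcp}
Let $T_0=m^{2-5\eps}$. There are $M\lesssim m^2$ and, for every claim $\alpha$, a nonadaptive randomized test $V_\alpha$ reading $\lesssim1$ symbols of $w\in\F^M$, such that:
\begin{enumerate}[label=(\alph*)]
\item For every $w$ there is an encoding $\sigma$ of some $t\in g^{-1}(0)$ such that $V_\alpha$ accepts $w$ with probability at most $1/2$ whenever $\alpha$ is false of $\sigma$.
\end{enumerate}
Moreover, for every $t\in\zo^m$ there is a distribution $\mathcal D_t$ on pairs $(\sigma,\pE)$, where $\sigma$ encodes $t$ and $\pE$ is a pseudo-expectation of degree $T_0$ on $\F^M$, such that:
\begin{enumerate}[label=(\alph*),start=2]
\item If $g(t)=0$, then $\pE$ is the expectation under an actual distribution.
\item If $q$ has degree $d\le T_0$, then $t\mapsto\E_{\mathcal D_t}\pE[q]$ has degree at most $m^{3\eps-1}d$.
\item If $\alpha$ is true of $\sigma$, and $q$ is the indicator that $V_\alpha$ rejects with some fixed coins, then $\pE[q]=0$.
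\end{enumerate}
\end{proposition}

The rest of this section proves the proposition.

\subsection{Equations that hide the input}

For each gate $v$ of the circuit for $g$, let $j_v$ be least with $h^{j_v}\ge mn_v$. Introduce variables $\sigma^v_\pi$ for $\pi\in[2h]^{j_v}$. By Lemma~\ref{lem:g}(ii) there are $\lesssim m^2$ of them. Consider the following \emph{long equations}.
\begin{enumerate}
\item Each $\sigma^v$ is a sharing. At every internal node of its recursion tree, compute the values of the $2h$ children by the linear formula in Lemma~\ref{lem:share}(iii). Impose the $h$ linear conditions saying that these values lie on a polynomial of degree less than $h$.
\item For each input $v$, $\ \sum_\pi\lambda_\pi\bigl((\sigma^v_\pi)^2-\sigma^v_\pi\bigr)=0$.
\item For each gate $v$ with predecessors $v',v''$, $\ \sum_\pi\lambda_\pi\bigl(\sigma^v_\pi-1+\sigma^{v'}_\pi\sigma^{v''}_\pi\bigr)=0$. Here $\pi\in[2h]^{j_v}$ is truncated when it indexes a shallower sharing. Repeating shares in this way gives a deeper sharing of the same value.
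\end{enumerate}
By Lemma~\ref{lem:share}(iii), the solutions are exactly the sharings of the gate values on some $t\in\zo^m$.

Each long equation has the form $\sum_z\varphi_z=0$, where $\varphi_z$ has degree at most two and involves at most three shares. The number of summands is a power of two, so we regard the indices $z$ as vertices of a hypercube. Introduce a flow variable for each edge of this hypercube, and replace the long equation by the equations ``$\varphi_z$ equals the net flow out of $z$''.

Call the resulting system $\mathcal S$. It has $\lesssim m^2$ equations, each of degree at most two in $O(\log m)$ variables. It does not constrain the output $g(t)$. The \emph{random solution for $t$} takes independent random sharings of the gate values, and then independent uniformly random feasible flows.

\begin{lemma}\label{lem:hide}
The joint distribution of any $K$ variables in the random solution for $t$ depends on at most $6K/m$ bits of $t$.
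\end{lemma}
\begin{proof}
In each hypercube, delete the edges whose variables were chosen, and fix a largest component. Suppose two zero-sum vectors $(\varphi_z)$ agree outside this component. Their difference is the net outflow of a flow inside it. Adding that flow is a bijection between their feasible flows, and it preserves the chosen variables.

By Fact~\ref{fact:cube}, the distribution of the chosen variables given all shares therefore depends on a fixed set of at most $6K$ shares. By Lemma~\ref{lem:share}(i), a gate $v$ matters only if at least $mn_v$ of these shares belong to it. Such gates have $\sum n_v\le6K/m$.
\end{proof}

\subsection{The polynomial encoding and its soundness}\label{sec:encoding}

Let $c$ be least such that $h^{c-1}$ is at least the number of equations of $\mathcal S$. That number does not depend on $p$. Then $c$ is bounded in terms of $\eps$, and $h^c\lesssim m^2$. Choose a prime $p\in[200ch,400ch]$, so that $p^c\lesssim m^2$, and a set $G\subseteq\F$ of size $h$.

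An \emph{array} is a function $a:G^c\to\F$. Write $\hat a$ for its interpolating polynomial, which has total degree at most $ch$. Let $Z(X)=\prod_{\gamma\in G}(X-\gamma)$. By division with remainder, a polynomial $W$ that vanishes on the grid $G^c$ can be written as
\begin{equation}\label{eq:quot}
W=\sum_{i=1}^c Z(x_i)R_i
\end{equation}
with $\deg R_i\le\deg W$.

Let $\mathcal A$ consist of the identity map of $\F^c$ and the $ch$ maps that overwrite one coordinate by a fixed element of $G$. A \emph{grid equation} in arrays $a_k$ is a condition
\[
\Phi\bigl(x;(a_k(Ax))_{k,\,A\in\mathcal A}\bigr)=0\qquad\text{for all }x\in G^c,
\]
where $\Phi$ has degree at most two in the entries $a_k(Ax)$, and its coefficients are fixed arrays evaluated at $x$.

We express $\mathcal S$ by grid equations. Give each equation of $\mathcal S$ its own line of $G^c$ in the last direction, and place copies of its variables on that line of an array $a_0$. One grid equation then states all of $\mathcal S$.

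The copies of each variable are equal exactly when $a_0=a_0\circ\theta$, for a permutation $\theta$ of $G^c$ that cycles through them. Every permutation of $G^c$ factors as $\theta_1\circ\dots\circ\theta_{2c-1}$, where each $\theta_k$ is a permutation changing only one coordinate \cite{Ben65}. We add arrays $a_1,\dots,a_{2c-2}$ and the grid equations $a_k=a_{k-1}\circ\theta_k$, with $a_{2c-1}$ meaning $a_0$.

Call these $2c$ grid equations the \emph{main equations}. A solution of them yields a solution of $\mathcal S$. Conversely, a solution of $\mathcal S$ determines arrays $a_k$ in which every entry is a copy of one variable or an unused zero.

We treat the output separately. Let the array $\kappa$ equal $\lambda_\pi$ at the position in $a_0$ of one copy of each $\sigma^{\rm out}_\pi$, and zero elsewhere. For an array or polynomial $a$, put
\[
\beta(a)=\sum_{x\in G^c}\kappa(x)a(x).
\]
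Then $\beta(a_0)=g(t)$ for a solution with input $t$, and $|\mathrm{supp}\,\kappa|\ge mn_{\rm out}>m^{2-\eps}$. Identify $G$ with $\zo^{\log_2h}$, so that $G^c$ is a hypercube of dimension $r=c\log_2h$. The \emph{output equation} is
\begin{equation}\label{eq:out}
\kappa(x)a_0(x)=\sum_{j=1}^r\bigl(b_j(x)-b_j(x\oplus e_j)\bigr).
\end{equation}
This is a linear grid equation in $a_0$ and new arrays $b_1,\dots,b_r$. It says that $b$ is a flow with net outflow $\kappa a_0$, so it is solvable if and only if $\beta(a_0)=0$.

\paragraph{The proof string.}
Let $\Delta=7ch$ and $\Delta'=17ch$. Replace the arrays $a_k,b_j$ by polynomials $P_k,B_j$ of total degree at most $\Delta$, and the coefficient arrays by their interpolating polynomials. Each grid equation then gives a polynomial $W$ of degree at most $15ch$, which should vanish on $G^c$.

The string $w$ consists of tables on $\F^c$ for all $P_k$ and $B_j$ and, for each grid equation, for \emph{quotients} $R_1,\dots,R_c$ of degree at most $\Delta'$. It is \emph{correct} if all degree bounds and all identities \eqref{eq:quot} hold. Its length is $M=O(p^c\log m)\lesssim m^2$.

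\paragraph{The tests.}
We use Fact~\ref{fact:ld} with $\delta=1/m$. The test $V_\alpha$ first runs a \emph{global check}: it applies the tester to every table, and uses the corrector to check each identity \eqref{eq:quot} at a random point. For $\alpha=(i,\pi,\gamma)$, it then applies the corrector to $P_0$ at a copy of $\sigma^i_\pi$, and compares the result with $\gamma$. In total it reads $\lesssim1$ symbols.

\begin{proof}[Proof of Proposition~\ref{prop:pcp}(a)]
If some table is far from low degree, the global check rejects with probability $1-o(1)$. Otherwise, consider the nearest polynomials. If they violate an identity, which has degree at most $18ch<p/10$, the check rejects with probability at least $0.9-o(1)$. In these two cases any encoding of a zero of $g$ will do.

In the remaining case the polynomials satisfy all grid equations, including \eqref{eq:out}. Hence $P_0$ holds an encoding $\sigma$ of some $t$ with $g(t)=0$, and the last step rejects each false claim with probability $1-o(1)$.
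\end{proof}

\subsection{Changing a proof away from the queries}

\begin{lemma}\label{lem:shift}
For every $S\subseteq\F^c$ there are a set $J_S\subseteq G^c$ with $|J_S|\le(ch+1)^2|S|$ and a polynomial $\chi_S$ of degree at most $2ch$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\chi_S=0$ on $S$, and $\chi_S=1$ on $G^c\setminus J_S$.
\item Suppose two tuples of polynomials of degree at most $\Delta$ satisfy a grid equation on $G^c$, and corresponding members differ by $\chi_S$ times a polynomial vanishing on $J_S$. Then the associated polynomials $W,W'$ satisfy $W'-W=\sum_iZ(x_i)R_i$, where the $R_i$ have degree at most $\Delta'$ and vanish on $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
The construction of $\chi=\chi_S$ follows \cite{AW09}. Let $S'=\bigcup_{A\in\mathcal A}A(S)$. For $x\in G^c$, let $\delta_x$ interpolate the indicator of $x$. Choose $J\subseteq G^c$ such that the restrictions $\delta_x|_{S'}$ with $x\in J$ form a basis for the span of all these restrictions. Then $|J|\le|S'|$.

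For $x\notin J$, subtract from $\delta_x$ a combination of the $\delta_{x'}$ with $x'\in J$, to obtain a polynomial $\delta'_x$ that vanishes on $S'$. It still satisfies $\delta'_x(x)=1$. So $\chi=\sum_{x\in G^c\setminus J}\delta_x\delta'_x$ is $0$ on $S'$ and $1$ on $G^c\setminus J$. With $J_S=\bigcup_{A\in\mathcal A}A(J)$, this proves (i).

For (ii), let the differences be $\chi E_k$. Since the equation is at most quadratic,
\[
W'-W=\sum_{k,A}(\chi\circ A)(E_k\circ A)H_{k,A}
\]
for polynomials $H_{k,A}$ of degree at most $ch+\Delta$. Therefore
\[
W'-W=\chi\cdot\bigl[W'-W\bigr]+\sum_{k,A}(\chi\circ A)H_{k,A}\cdot\bigl[(1-\chi)(E_k\circ A)\bigr].
\]
Every bracket vanishes on $G^c$. For the first this is the hypothesis. For the others, $1-\chi$ vanishes on $G^c\setminus J$ and $E_k\circ A$ vanishes on $J$. Expand each bracket by \eqref{eq:quot}. The factors $\chi$ and $\chi\circ A$ outside the brackets vanish on $S$, and the resulting quotients have degree at most $2\Delta+3ch=\Delta'$.
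\end{proof}

Fix a choice of $\chi_S$ and $J_S$ for every $S$. Delete from the hypercube $G^c$ all edges touching $J_S$, and fix a largest component. Let $J_S^+$ consist of $J_S$ and all vertices outside that component. By Fact~\ref{fact:cube}, for large $m$,
\begin{equation}\label{eq:J}
|J_S^+|\le(2r+1)(ch+1)^2|S|\le\frac{m^{3\eps}}{12c}\,|S|.
\end{equation}

\subsection{The pseudo-expectation}

Write $w=(u,y)$. The part $u$ holds the $P_k$ and the quotients of the main equations. The part $y$ holds the $B_j$ and the quotients of the output equation. We will always choose an actual $u$, and only $y$ will be pseudo-distributed.

Let $U$ be the space of polynomials of degree at most $\Delta$. Say that $y$ \emph{matches} $P\in U$ if its tables obey their degree bounds and satisfy \eqref{eq:quot} for the output equation with $P_0=P$. This condition is linear and homogeneous in $(P,y)$. A matching $y$ exists if and only if $\beta(P)=0$. Let $\mathcal K$ be the space of strings that match $0$. For $S\subseteq\F^c$, define the subspace
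\[
U_S=\{\chi_SE\in U: E\text{ vanishes on }J_S^+\}.
\]

\begin{lemma}\label{lem:US}
The spaces $U_S$ have the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $P\in U_S$ and $\beta(P)=0$, then $P$ is matched by some $y$ whose tables all vanish on $S$.
\item If $|S_1|,|S_2|,|S_3|\le T_0$, then some $P\in U_{S_1}\cap U_{S_2}\cap U_{S_3}$ has $\beta(P)=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), the array $\kappa P$ sums to zero and is supported on the component used to define $J_S^+$. So \eqref{eq:out} has a solution in which every $b_j$ vanishes on $J_S$. The polynomials $B_j=\chi_S\hat b_j$ agree with $b_j$ on the grid and vanish on $S$. Lemma~\ref{lem:shift}(ii), applied to the zero tuple and $(P,B_1,\dots,B_r)$, supplies quotients that vanish on $S$.

For (ii), by \eqref{eq:J} the three sets $J_{S_i}^+$ have total size at most $m^{2-2\eps}<|\mathrm{supp}\,\kappa|$. Pick $x\in\mathrm{supp}\,\kappa$ outside them, and take $P=\chi_{S_1}\chi_{S_2}\chi_{S_3}\delta_x/\kappa(x)$. Its degree is at most $7ch$.
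\end{proof}

Let $\xi\in\mathcal K^\perp$ have weight at most $T_0$. Let $S(\xi)\subseteq\F^c$ be the set of points at which $\xi$ is nonzero in some table. If $\beta(P)=0$, then $\langle\xi,y\rangle$ has the same value $L_\xi(P)$ for every $y$ matching $P$. This defines a linear functional on the hyperplane $\ker\beta$ of $U$. It vanishes on $U_{S(\xi)}\cap\ker\beta$, by Lemma~\ref{lem:US}(i). By Lemma~\ref{lem:US}(ii), it therefore has a unique linear extension $L_\xi:U\to\F$ that vanishes on $U_{S(\xi)}$.

These extensions are compatible. If $\xi,\xi',\xi-\xi'\in\mathcal K^\perp$ all have weight at most $T_0$, then
\begin{equation}\label{eq:add}
L_{\xi-\xi'}=L_\xi-L_{\xi'}.
\end{equation}
Indeed, the two sides agree on $\ker\beta$, and both vanish on a polynomial with $\beta=1$ given by Lemma~\ref{lem:US}(ii).

For a fixed $u$ whose first table is $P_0\in U$, define $\pE_u$ by substituting $u$ and setting
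\[
\pE_u\bigl[\omega^{\langle\xi,y\rangle}\bigr]=
\begin{cases}\omega^{L_\xi(P_0)}&\text{if }\xi\in\mathcal K^\perp,\\0&\text{otherwise,}\end{cases}
\]
for $\xi$ of weight at most $T_0$. By \eqref{eq:add}, $L_0=0$, so $\pE_u[1]=1$.

To check positivity, let $q=\sum_\xi q_\xi\omega^{\langle\xi,y\rangle}$ have degree at most $T_0/2$. Group the vectors of weight at most $T_0/2$ into classes modulo $\mathcal K^\perp$, and pick a member $\xi_C$ of each class $C$. By \eqref{eq:add},
\[
\pE_u[|q|^2]=\sum_C\Bigl|\sum_{\xi\in C}q_\xi\,\omega^{L_{\xi-\xi_C}(P_0)}\Bigr|^2\ge0 .
\]

We now define $\mathcal D_t$. Draw the random solution of $\mathcal S$ for $t$, and let $\sigma$ be its input shares. Choose each $P_k$ uniformly among the members of $U$ that agree with $a_k$ on the grid. For each main equation, choose the quotients uniformly among the tuples of degree at most $\Delta'$ satisfying \eqref{eq:quot}. This gives $u$, and the sample is $(\sigma,\pE_u)$.

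\begin{proof}[Proof of Proposition~\ref{prop:pcp}(b)--(d)]
If $g(t)=0$, then $\beta(P_0)=0$, and $\pE_u$ is the expectation over a uniformly random $y$ matching $P_0$. This proves (b).

For (c), it suffices to consider a character $\omega^{\langle\zeta,u\rangle+\langle\xi,y\rangle}$ of weight at most $d$. If $\xi\notin\mathcal K^\perp$, its pseudo-expectation is always zero. Otherwise it is $\omega^{\langle\zeta,u\rangle+L_\xi(P_0)}$. Let $S_1=S(\zeta)$ and $S_2=S(\xi)$. Call a variable of $\mathcal S$ \emph{exposed} if some array $a_k$ has a copy of it in $J_{S_1}^+\cup J_{S_2}^+$. By \eqref{eq:J}, at most $m^{3\eps}d/6$ variables are exposed.

Take two solutions of $\mathcal S$ that agree on the exposed variables, with arrays $a_k$ and $a'_k$. Their outputs may differ. The map
\[
P_k\longmapsto P_k+\chi_{S_1}\chi_{S_2}(\hat a'_k-\hat a_k)
\]
is a bijection from the extensions of $a_k$ in $U$ to those of $a'_k$. For each choice of the $P_k$, Lemma~\ref{lem:shift}(ii) gives a translation from the old set of valid quotients onto the new one that changes no value on $S_1$. This couples the two distributions of $u$ so that $\langle\zeta,u\rangle$ is unchanged. The value $L_\xi(P_0)$ is unchanged too, because $P_0$ moves by an element of $U_{S_2}$.

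Hence, given the solution of $\mathcal S$, the mean pseudo-expectation of the character depends only on the exposed variables. By Lemma~\ref{lem:hide}, its overall mean depends on at most $m^{3\eps-1}d$ bits of $t$. This proves (c).

For (d), the last step of $V_\alpha$ reads only the actual table $P_0$, and it accepts true claims. Let $q'$ be the indicator that the global check rejects with the fixed coins. It has degree $\lesssim1$, so by (c) the number $\E_{\mathcal D_t}\pE[q']$ does not depend on $t$. It is zero when $g(t)=0$, since $w$ is then a correct proof string. As $\pE[q']\ge0$ always, we get $\pE[q']=0$ on the support of every $\mathcal D_t$.
\end{proof}

\section{Separation between $\Q_0$ and $\Q$}\label{sec:sep}

\subsection{The function}

Let $k=\lceil5\log_2m\rceil$. An \emph{address} is a string $\ell\in\zo^k$.

\paragraph{Fixed coins.}
A \emph{node} is a pair $(\alpha,\rho)$ of a claim and a binary string of length at most $k$. The nodes with a given $\alpha$ form a binary tree whose leaves are the addresses. To each node we attach $O(\log m)$ fixed coin sequences for $V_\alpha$. Given $w$, the node is \emph{open} if $V_\alpha$ accepts with all of them. The claim $\alpha$ \emph{supports} $\ell$ if $(\alpha,\rho)$ is open for every prefix $\rho$ of $\ell$. Let $\mathrm{acc}_\alpha(w)$ be the acceptance probability of $V_\alpha$ with fresh coins.

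\begin{lemma}\label{lem:coins}
The coins can be fixed so that, for every $w$, at most $B\lesssim m^2$ nodes $(\alpha,\rho)$ with $\mathrm{acc}_\alpha(w)\le3/4$ are open.
\end{lemma}
\begin{proof}
Let $N=m^{O(1)}$ be the number of nodes. Give each node $\lceil\log_{4/3}N\rceil$ independent random coin sequences. For a fixed $w$, the nodes in question are open independently, each with probability at most $1/N$. So $B$ of them are open with probability at most $\binom NBN^{-B}\le1/B!$. For $B=\lceil M\log_2p\rceil+2$ this is less than $p^{-M}$. Take a union bound over $w$.
\end{proof}

\paragraph{Address blocks.}
A \emph{block} $X$ consists of strings $X_{i,b}\in\zo^m$ for $i\in[m]$ and $b\in\zo$.
\begin{itemize}
\item A \emph{$0$-witness} for $X$ consists of a string $t$, the gate values showing $g(t)=0$, and, for each $i\in[m]$, a term satisfied by $X_{i,t_i}$.
\item A \emph{$1$-witness} for $X$ consists of a term $\tau$ and, for each $i$ assigned by $\tau$, the gate values showing $g(X_{i,1-\tau_i})=0$.
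\end{itemize}

\begin{lemma}\label{lem:duel}
Given an alleged $0$-witness and an alleged $1$-witness for $X$, a deterministic procedure with $\lesssim1$ queries names one that is incorrect.
\end{lemma}
\begin{proof}
Read $\tau$. If it is not a term, the $1$-witness is incorrect. If $t$ satisfies $\tau$, the $0$-witness is incorrect. Otherwise take the first $i$ with $t_i=1-\tau_i$, and check the term listed for $X_{i,t_i}$. If this check fails, the $0$-witness is incorrect. If it succeeds, then $g(X_{i,1-\tau_i})=1$ and the $1$-witness is incorrect.
\end{proof}

\begin{definition}[the function $F$]
The input consists of blocks $X^1,\dots,X^k$, a string $w\in\F^M$, and a cell $Y_\ell$ for each address $\ell$. Field elements are written in binary and read modulo $p$. The cell $Y_\ell$ is \emph{valid} if its first bit is $1$ and the following conditions hold.
\begin{enumerate}[label=(V\arabic*)]
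\item For each $j\in[k]$, it contains an $\ell_j$-witness for $X^j$.
\item It contains a term $\tau$ and, for each $i$ assigned by $\tau$, a depth-$j_0$ sharing $\bar\sigma^i$ of $\tau_i$, together with the values at the internal nodes of its recursion tree.
\item Each of its \emph{listed claims} $(i,\pi,\bar\sigma^i_\pi)$ supports $\ell$.
\end{enumerate}
The value of $F$ is $1$ if some cell is valid, and $0$ otherwise.
\end{definition}

The function $F$ is total. Validity of a cell is a conjunction of $\lesssim m$ checks, each decided with $\lesssim1$ queries: one for each gate, term, node of a sharing, and listed claim. Any cell, valid or not, lists $\lesssim m$ distinct claims. The list is empty if its entry $\tau$ is not a term.

For two distinct addresses, apply Lemma~\ref{lem:duel} to their cells at the first coordinate where the addresses differ. We call this a \emph{duel}. The address with the incorrect witness loses, so a valid cell never loses.

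\subsection{Bounded-error algorithms}

\begin{proposition}\label{prop:upper}
$\Q(F)\lesssim\sqrt m$ and $\R(F)\lesssim m$.
\end{proposition}
\begin{proof}
We first draw and fix classical randomness for two tests. After that, both are deterministic procedures with $\lesssim1$ queries.

The first test estimates $\mathrm{acc}_\alpha(w)$ from $O(\log m)$ runs, and declares $\alpha$ \emph{rare} if the estimate is at most $5/8$. With probability $1-o(1)$, simultaneously for all claims,
\[
\mathrm{acc}_\alpha(w)\le1/2\ \Longrightarrow\ \alpha\text{ is rare}\ \Longrightarrow\ \mathrm{acc}_\alpha(w)\le3/4 .
\]
Let $N_\ell$ be the number of claims listed in $Y_\ell$ that are rare and support $\ell$. The second test samples $\lesssim1$ listed claims to estimate $N_\ell$ within $m/4$, and declares $\ell$ a \emph{candidate} if the estimate is at least $3m/4$. With probability $1-o(1)$, simultaneously for all addresses,
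\[
N_\ell\ge m\ \Longrightarrow\ \ell\text{ is a candidate}\ \Longrightarrow\ N_\ell\ge m/2 .
\]
Assume from now on that both events occur.

\paragraph{A valid cell is a candidate.}
Let $Y_\ell$ be valid, and take $t$ and $\sigma$ from Proposition~\ref{prop:pcp}(a). Since $g(t)=0$, the term in (V2) has $\tau_i\ne t_i$ for some $i$. By Lemma~\ref{lem:share}(ii), $\bar\sigma^i$ and $\sigma^i$ differ in at least $m$ shares. The corresponding listed claims are false of $\sigma$, hence rare, and they support $\ell$ by (V3). So $N_\ell\ge m$.

\paragraph{Finding candidates.}
Let $\mathcal P$ be a property of addresses that is decidable with $\lesssim1$ queries. Add a source and a sink to the forest of nodes, with the following edges.
\begin{itemize}
\item An edge from the source to each root $(\alpha,\varnothing)$, present if $\alpha$ is rare and the root is open.
\item The tree edges, each present if its child endpoint is open.
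\item An edge from each leaf $(\alpha,\ell)$ to the sink, present if $\ell$ is a candidate satisfying $\mathcal P$.
\end{itemize}
If some candidate satisfies $\mathcal P$, there are at least $m/2$ edge-disjoint present paths of length $k+2$ from source to sink. They carry a unit flow of energy at most $2(k+2)/m$. Otherwise the component of the source omits the sink, and it contains at most $B$ nodes by Lemma~\ref{lem:coins}. The edges leaving it number at most $2B$ plus the number of claims, which is $\lesssim m^2$.

By Fact~\ref{fact:st}, we can decide which case holds with $\lesssim\sqrt m$ quantum queries and error $1/m$. Order the addresses at random and use binary search for the first candidate satisfying $\mathcal P$. This samples a uniformly random such candidate, or reports that there is none, with $\lesssim\sqrt m$ queries and error $O(k/m)$.

\paragraph{The quantum algorithm.}
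Run at most $k+10$ rounds. A \emph{survivor} is a candidate that has not been a pivot and wins its duel against every earlier pivot. In each round, sample a uniformly random survivor as the next pivot, and stop if there is none.

If there are $n$ survivors, the expected number after the round is $(n-1)/2$. So with probability at least $1-2^{-10}-o(1)$ none remains at the end. A valid cell can stop being a survivor only by becoming a pivot. Finally, test the validity of each pivot by Grover search for a failed check, with error $1/m$, and accept if one is valid. The total cost is $\lesssim\sqrt m$.

\paragraph{The randomized algorithm.}
Let $N'\lesssim m^2$ be the number of claims, and sample $\lceil10N'/m\rceil$ of them. If $Y_\ell$ is valid, then with probability at least $1-e^{-10}$ one of them is rare and supports $\ell$. For every rare sample, explore the open nodes reachable from its root. By Lemma~\ref{lem:coins}, the expected total number of nodes is $O(B/m)\lesssim m$. Reject if the exploration exceeds a hundred times this bound. Otherwise run a knockout tournament of duels among the addresses reached, and accept if there is a winner and it passes all checks. This uses $\lesssim m$ queries.
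\end{proof}

\subsection{The zero-error lower bound}

\begin{proposition}\label{prop:lower}
$\Q_0(F)>T_0/4=m^{2-5\eps}/4$.
\end{proposition}
\begin{proof}
Suppose an algorithm with $T\le T_0/4$ queries never answers $0$ on a $1$-input, and answers $0$ with probability at least $1/2$ on every $0$-input. Defer its measurements to the end, and let $\Pi$ project onto the answer $0$. Fix one binary representation for each field element. Every state of the algorithm then has degree at most $T$ as a function of $w$, and also as a function of $X=(X^1,\dots,X^k)$.

\paragraph{The experiment.}
For $b\in\zo$, define a distribution $\mathcal B_b$ on blocks. Draw $t\sim\nu_b$, and then independently $X_{i,t_i}\sim\nu_1$ and $X_{i,1-t_i}\sim\nu_0$ for all $i$. The distributions $\mathcal B_0$ and $\mathcal B_1$ agree on every set of at most $m^{2-2\eps}$ bits. Indeed, such a set has more than $m^{1-\eps}$ bits in the pair $(X_{i,0},X_{i,1})$ for at most $m^{1-\eps}$ indices $i$. By Lemma~\ref{lem:g}(iii), its distribution given $t$ depends only on those $t_i$, and their distribution does not depend on $b$.

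Draw a uniformly random address $\ell$ and independent blocks $X^j\sim\mathcal B_{\ell_j}$. Independently, draw $t^*\sim\nu_1$ and $(\sigma,\pE)\sim\mathcal D_{t^*}$. Call the outcome \emph{good} if every string drawn from $\nu_b$ has $g$-value $b$, for both values of $b$. There are $O(km)$ such strings, so the outcome is good with probability $1-o(1)$.

For a good outcome, each $X^j$ has an $\ell_j$-witness, and $t^*$ satisfies a term $\tau$. Fill cell $\ell$ with a leading $1$, these witnesses, $\tau$, and the sharings $\bar\sigma^i=\sigma^i$ with their internal values. Then (V1) and (V2) hold. Leave all other cells zero. For a bad outcome, leave every cell zero.

Let $\phi(w)$ be the final state with these cells, and let $\psi(w)$ be the final state with all cells zero. For a vector-valued function $v$ of degree at most $T$ in $w$, which may depend on the outcome, put
\[
\|v\|_*^2=\E\,\pE\bigl[\|v(w)\|^2\bigr].
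\]
By positivity of $\pE$, $\|\cdot\|_*$ is a seminorm. It does not increase under projections that are independent of $w$.

\paragraph{With empty cells, the algorithm answers $0$.}
Fix $X$ and let $q=\|\Pi\psi\|^2$. No cell is valid, so $q(w)\ge1/2$ for every $w$. By Proposition~\ref{prop:pcp}(c), the function $t\mapsto\E_{\mathcal D_t}\pE[q]$ has degree at most $m^{1-\eps}$. It therefore has the same mean under $\nu_1$ and $\nu_0$. It is nonnegative because $q$ is a sum of squares, and it is at least $1/2$ on $g^{-1}(0)$ by Proposition~\ref{prop:pcp}(b). Hence
\begin{equation}\label{eq:one}
\|\Pi\psi\|_*^2\ge\tfrac12(1-m^{-2}).
\end{equation}

\paragraph{With the filled cell, it does not.}
Fix a good outcome. Let $I(w)$ be the indicator of (V3) for cell $\ell$. It depends on $\lesssim m$ symbols. It is the conjunction of runs of tests $V_\alpha$ with fixed coins, all on claims true of $\sigma$. If $q_1,q_2,\dots$ are their rejection indicators, then $1-I$ and $\sum_jq_j-(1-I)$ are nonnegative functions of $\lesssim m$ symbols. Proposition~\ref{prop:pcp}(d) gives $\pE[1-I]=0$.

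Now let $q=\|\Pi\phi\|^2$. Whenever $I(w)=1$ the input is a $1$-input, so $qI=0$ identically. Since $q$ has degree at most $T_0/2$, Cauchy--Schwarz gives
\[
\pE[q]^2=\pE[q(1-I)]^2\le\pE[q^2]\,\pE[1-I]=0 .
\]
For a bad outcome $\pE[q]\le1$, because $1-q$ is a sum of squares. Hence
\begin{equation}\label{eq:two}
\|\Pi\phi\|_*^2=o(1).
\end{equation}

\paragraph{The two runs are close.}
We apply the hybrid argument \cite{BBBV97} in the seminorm. Let $\psi_s$ be the state before query $s$ with all cells zero, and let $\Pi_\ell$ project onto queries to cell $\ell$. Let $D$ be the difference between the oracles of the two runs. It does not depend on $w$, and $D^\dagger D\preceq4\Pi_\ell$.

We have $\phi-\psi=\sum_{s=1}^TU_sD\psi_s$, where $U_s$ is the rest of the computation that produces $\phi$. Each summand has degree at most $T$, and $\|U_sD\psi_s\|^2=\|D\psi_s\|^2$ for every $w$. Also $4\|\Pi_\ell\psi_s\|^2-\|D\psi_s\|^2$ is a sum of squares of functions of degree at most $T$. Thus
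\[
\|\phi-\psi\|_*\le2\sum_{s=1}^T\|\Pi_\ell\psi_s\|_* .
\]
For each address $a$, let $q_a(X)$ be the mean of $\pE[\|\Pi_a\psi_s\|^2]$ over the choice of $\pE$. This choice is independent of $(\ell,X)$. The polynomials $q_a$ have degree at most $2T\le m^{2-2\eps}$, and $\sum_aq_a(X)\le1$ by positivity. Since $\mathcal B_0$ and $\mathcal B_1$ agree up to that degree, $\E[q_a(X)\mid\ell]$ does not depend on $\ell$. Therefore
\[
\|\Pi_\ell\psi_s\|_*^2=\E[q_\ell(X)]=2^{-k}\sum_a\E[q_a(X)]\le2^{-k}.
\]
It follows that $\|\phi-\psi\|_*\le2T\,2^{-k/2}=o(1)$, which contradicts \eqref{eq:one} and \eqref{eq:two}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:upper} and~\ref{prop:lower}, there is an absolute constant $C$ with
\[
\Q(F)\le m^{1/2+C\eps},\qquad\R(F)\le m^{1+C\eps},\qquad\Q_0(F)\ge m^{2-6\eps}
\]
for infinitely many $m$. Choose $\eps$ small in terms of $\eta$. Since $\Q_0=O(\Q^4)$, we also have $\Q(F)\to\infty$.
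\end{proof}

\section{Certification complexity for $\Q_0$ and $\QE$}

Call $a(x)$ a \emph{$T$-query amplitude} if $a(x)=\langle0|U_x|0\rangle$ for a unitary circuit $U_x$ with $T$ queries. We use three standard properties. Amplitudes can be multiplied, and their costs add. A linear combination of amplitudes with coefficients of $\ell_1$-norm at most $1$ is an amplitude, at the largest of their costs. Finally, if $y(x)=\sin^2(\theta/2)$ is a weighted average of input bits, then $\cos j\theta$ is a $j$-query amplitude, given by $j$ Grover iterations.

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
Let $f$ be nonconstant, of degree $d$. After negations, we may assume that the input to certify is $z=0^n$ and that $f(z)=0$. Take a fractional certificate $v$ at $z$, of total weight $K$ with $1\le K\le\FC(f)$.

Write $f=\sum_Sc_Sx^S$, where $x^S=\prod_{i\in S}x_i$. If $c_S\ne0$, then some $1$-input is supported inside $S$, so $v(S):=\sum_{i\in S}v_i\ge1$. The Fourier coefficients of $f$ are integer multiples of $2^{-d}$, so by Parseval their $\ell_1$-norm is at most $2^d$. Expanding each character gives $\sum_S|c_S|\le6^d$.

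Let $y(x)=\sum_iv_ix_i/K$ and $N=\lceil2\sqrt K\rceil$. For an integer $r$, and $y=\sin^2(\theta/2)$, put
\[
P(y)=\left(\frac{\sin(N\theta/2)}{N\sin(\theta/2)}\right)^{2r}.
\]
This power of the Fej\'er kernel is a convex combination of the functions $\cos j\theta$ with $j\le rN$. It is a polynomial in $y$ of degree at most $rN$, with $P(0)=1$ and $0\le P\le4^{-r}$ on $[1/K,1]$.

The function $a(x)=P(y(x))(1-f(x))$ is $1$ at $z$ and $0$ on $f^{-1}(1)$. Let $y_S$ be the $v$-weighted average of the bits outside $S$, or $0$ if they have no weight. Then
\[
a(x)=P(y(x))-\sum_Sc_S\,x^S\,P\!\left(\frac{v(S)}K+\Bigl(1-\frac{v(S)}K\Bigr)y_S(x)\right).
\]
When $c_S\neq0$, the last factor is a polynomial in $y_S$ bounded by $4^{-r}$ on all of $[0,1]$. Each of its at most $rN+1$ cosine coefficients therefore has absolute value at most $2\cdot4^{-r}$.

Each $x^S$ is an $O(d)$-query amplitude. So $a$ is a linear combination of $O(rN+d)$-query amplitudes, with $\ell_1$-norm at most
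\[
1+2(rN+1)\,6^d\,4^{-r}.
\]
Since $f$ depends on at most $d\,6^d$ variables, $\log K=O(d)$. Hence some $r=O(d)$ makes this norm at most $2$, and $a/2$ is an $O(d\sqrt K)$-query amplitude.

The corresponding circuit returns to $|0\rangle$ with probability $1/4$ on $z$, and with probability $0$ on every $1$-input. One round of amplitude amplification turns these probabilities into $1$ and $0$. Thus $\QE^\cert(f)=O(\deg(f)\sqrt{\FC(f)})$. The theorem follows from $\sqrt{\FC}=\Theta(\QC)$, $\QC\le\Q$ and $\deg=O(\Q^2)$ \cite{ABK21}.
\end{proof}

\section{Conclusion and further work}

For total functions, the optimal exponent for $\Q_0$ is $4$ in terms of $\Q$ and $2$ in terms of $\R$. Our construction loses factors $m^{O(\eps)}$ and fixes its coins by the probabilistic method. It would be interesting to have an explicit function with only a polylogarithmic loss.

The optimal exponent for $\Q_0^\cert$ in terms of $\Q$ lies between $2$, by $\mathsf{OR}$, and $3$, by Theorem~\ref{thm:cert}. We do not know its value. We also do not know whether Theorem~\ref{thm:main} has an analogue in communication complexity.

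\appendix
\section{Proof of Lemma~\ref{lem:g}}\label{app:g}

Sherstov \cite[Theorem~1.1]{She22} proved that for every constant $\delta>0$ and every $s$ there is a function $f_0:\zo^s\to\zo$ with a DNF of constant width and polynomial size, whose $1/3$-approximate degree is $d=\Omega(s^{1-\delta})$. Take $\delta=\eps/2$, and let $s^a$ bound the number of terms.

By linear programming duality, there are distributions $\mu_0,\mu_1$ that agree on every set of fewer than $d$ coordinates and satisfy $\E_{\mu_1}f_0-\E_{\mu_0}f_0>2/3$. In particular, $\Pr_{\mu_b}[f_0=b]>2/3$.

Let $r=\lceil\log^2s\rceil$ and $D=\lceil(a+2)/\eps\rceil$. Take the complete tree of depth $D$ and arity $2rs$, whose $m=(2rs)^D$ leaves are the input bits. Divide the children of each internal node into groups of size $s$, indexed by $(b,j)\in\zo\times[r]$.

We define two bits $A_v^0,A_v^1$ at each node $v$. At a leaf, $A_v^b$ indicates that the input bit equals $b$. A group of children is \emph{satisfied} if some term of $f_0$ has $A_u^e=1$ for each of its literals ``child $u$ has value $e$''. At an internal node, $A_v^b$ indicates that more than half of the groups $(b,j)$ are satisfied. Let $g=A^1_{\rm root}$.

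Unfolding the definition gives a DNF of width $O(r)^D$, which proves (i). Each node needs at most $s^{a+1}$ NAND gates for large $s$, and they depend only on the leaves below it. The sum in (ii) is therefore at most $(D+1)s^{a+1}m\le m^{1+\eps}$.

To sample from $\nu_b$, label the root $b$ and proceed downwards. A node labelled $e$ labels its groups $(e,j)$ from $\mu_1$ and its groups $(1-e,j)$ from $\mu_0$, all independently. The sample is the string of leaf labels.

We claim that any set of fewer than $d^i$ leaves below a node of height $i$ has a distribution independent of that node's label. Indeed, fewer than $d$ children have $d^{i-1}$ or more of these leaves below them. By induction only the labels of those children matter, and their joint distribution does not depend on the parent's label. Since $d^D>m^{1-\eps}$ for large $s$, this proves (iii).

Finally, consider a node labelled $e$. By Hoeffding's inequality, except with probability $2\exp(-r/18)$, the function $f_0$ is $1$ on the labels of more than half of its groups $(e,j)$ and of less than half of its groups $(1-e,j)$. This holds at all internal nodes except with probability $2m\exp(-r/18)\le m^{-2}$. In that case, induction from the leaves shows that every node $v$ labelled $e$ has $A_v^e=1$ and $A_v^{1-e}=0$. This proves (iv). \qed

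\end{document}
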